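# A Hecke algebra attached to the 2-adic cohomology of $SL_3(\mathbb Z)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma_n$ be the principal congruence subgroup of level $2^n$ in $SL_3(\mathbb Z)$. Let $\mathbb T$ be the completed Hecke algebra attached to the groups $H^j(\Gamma_n,\mathbb Z/2^m)$. We prove that $\mathbb T$ is a power series ring over $\mathbb Z_2$ in four variables, given by the Hecke operators at 3 and 5. We also prove that $\varprojlim H^3(\Gamma_n,\mathbb Z_2)$ is a product of copies of $\mathbb T$.

This carries the theorem of Nicolas and Serre over to a group with no Shimura variety. It implies that every odd 2-adic representation of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ in $SL_3$ that is unramified outside 2 and has pro-2 image comes from an eigenclass in completed cohomology. No self-duality is assumed. The proof identifies the leading terms of Hecke operators with central elements of a Clifford algebra.

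## 1. The module $M$, and a Clifford algebra

Nicolas and Serre [19] showed that the Hecke algebra of the mod 2 modular forms of level 1 is $\mathbb F_2[[T_3,T_5]]$. They also showed that the odd forms have a basis adapted to $T_3$ and $T_5$. Monsky [17], [18] found analogues in levels 3 and 5, which Deo and Medvedovsky [9] completed. For other primes and levels see [3], [8], [16], [20]. All this work concerns $GL_2$ over $\mathbb Q$, where one has $q$-expansions and a dense set of classical eigenforms.

For $GL_3$ there are no $q$-expansions, and the classical eigenforms are not expected to be dense. Calegari and Emerton [6], [10] nevertheless predict the size of the completed homology and the dimension of the Hecke algebra. They expect this algebra to be a Galois deformation ring. For $SL_3(\mathbb Z)$ the predictions are codimension 1 and Krull dimension 5.

Gee and Newton [11] derived statements of this kind at non-Eisenstein maximal ideals from several hypotheses. The main one is a bound on the size of a mod $p$ Hecke eigenspace. Such bounds are proved for forms of $GL_2$ in [5] and [23], and related local-global compatibility over CM fields is studied in [12] and [13]. We know of no earlier determination of a completed Hecke algebra for $GL_n$ over $\mathbb Q$ with $n>2$. Here we settle the case $n=3$ at the prime 2, in tame level 1.

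Put $\Gamma=SL_3(\mathbb Z)=PGL_3(\mathbb Z)$ and $K=SL_3(\mathbb Z_2)=PGL_3(\mathbb Z_2)$. Let $\Gamma_n$ and $K_n$ be their principal congruence subgroups of level $2^n$. For $n\ge2$, let $Y_n$ be the 5-manifold $\Gamma_n\backslash SL_3(\mathbb R)/SO(3)$.

For an odd prime $p$, the matrices $\mathrm{diag}(p,1,1)$ and $\mathrm{diag}(p,p,1)$ give Hecke operators $T_{p,1}$ and $T_{p,2}$. They act functorially on the cohomology of $\Gamma_n$ with coefficients in any $K_n$-module. Set
$$M=\varprojlim H^3(\Gamma_n,\mathbb Z_2),\qquad W=\varinjlim H^2_c(Y_n,\mathbb F_2),$$
the first limit being under corestriction. By Poincaré duality, $W$ is the continuous dual of $M/2M$. Let $\mathbb T$ be the closed subring of $\mathrm{End}_K(M)$ generated by the $T_{p,i}$. Corollary 3.5 shows that it is the algebra of the abstract. We prove:

1. $\mathbb T=\mathbb Z_2[[X_1,X_2,X_3,X_4]]$, where the $X_i$ are $T_{3,1}-1$, $T_{3,2}-1$, $T_{5,1}-1$, $T_{5,2}-1$.
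2. $M$ is a product of copies of $\mathbb T$. So the Hecke algebra of $W$ is $\mathbb F_2[[X_1,\dots,X_4]]$, and $W$ has a basis adapted to the $X_i$.
3. Let $E$ be a local field of residue characteristic 2. Let $\rho:\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)\to SL_3(E)$ be continuous and unramified at odd primes, with pro-2 image. If $E$ has characteristic 0, assume $\rho$ is non-trivial on complex conjugation. Then $\rho$ is attached to a non-zero Hecke eigenvector in $\mathrm{Hom}_{\rm cts}(M,\mathcal O_E)$.
4. $M$ has codimension 1 over the Iwasawa algebra, and its fibre at the maximal ideal of $\mathbb T$ has dimension 3. The dimensions of $H^2(\Gamma_n,\mathbb F_2)$ and $H^3(\Gamma_n,\mathbb F_2)$ lie between two positive multiples of $2^{7n}$.

We filter the Iwasawa algebra so that its graded ring is a Clifford algebra. Section 2 studies a central element $F$ of degree 8. In sections 3 and 4 the Voronoi complex bounds $M$ from above, and the boundary bounds it from below. Together the bounds show that $\mathrm{gr}\,M$ is generically a simple module on the hypersurface $F=0$.

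This leaves so few possible leading terms for Hecke operators that the Eisenstein series determine them (section 5). Galois representations appear only in section 6, through Scholze's theorem [22]. Over $\mathbb Q$ that theorem rests on Arthur's classification; sections 1 to 5 do not use it.

Let $k=\bar{\mathbb F}_2$, $G=SL_3(\mathbb F_2)$ and $\mathfrak g=\mathfrak{sl}_3(\mathbb F_2)$. We also view $\mathfrak g$ as matrices modulo scalars. It is the Steinberg module of $G$, so it is absolutely irreducible and projective. Its trace form is non-degenerate.

**Definition 1.1.** $S$ is the symmetric algebra of $\mathfrak g$, with generators $z(a)$ of degree 2. The generic matrix $\xi\in S\otimes\mathfrak g$ is defined by $z(a)=\mathrm{tr}(\xi a)$. For a matrix $y$, we get $y^{\rm Fr}$ by squaring each entry. Put $\eta=\xi^{\rm Fr}$.

$B$ is the Clifford algebra over $S$ with generators $x(y)$, linear in $y\in S\otimes\mathfrak g$, and relations
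$$x(y)^2=\mathrm{tr}\big(\xi(y^2+y^{\rm Fr})\big).$$
For $a\in\mathfrak g$ we give $x(a)$ degree 1.

So $B$ is free of rank $2^8$ over $S$, and its Hilbert series is $(1-t)^{-8}$.

**Definition 1.2.** $\Lambda=\mathbb Z_2[[K_1]]$. For $n\in\frac12\mathbb Z$, $\mathrm{Fil}^n\Lambda$ is the closed span of the products $2^i(\gamma_1-1)\cdots(\gamma_j-1)$ with $\gamma_1,\dots,\gamma_j\in K_1$ and $\frac32i+j\ge n$. The class of 2 in degree $\frac32$ is $\varepsilon$.

**Theorem 1.3.** $\mathrm{gr}\,\Lambda=B[\varepsilon]$.

*Proof.* Since $[\mathfrak g,\mathfrak g]=\mathfrak g$, the closed commutator subgroup of $K_1$ is $K_2$. So $K_2-1\subset\mathrm{Fil}^2$. Each element of $K_3$ is the square of an element of $K_2$. The identity
$$\gamma^2-1=(\gamma-1)^2+2(\gamma-1)$$
then gives $K_3-1\subset\mathrm{Fil}^{7/2}$.

Let $x(a)$ be the class of $\gamma-1$ in degree 1, where $\gamma\equiv1+2a\bmod4$. Let $z(a)$ be the class of $\gamma-1$ in degree 2, where $\gamma\equiv1+4a\bmod 8$. Both are additive in $a$. The $z(a)$ are central because $[K_1,K_2]\subset K_3$. The identity above gives $x(a)^2=z(a^2+a)$. So $B[\varepsilon]$ maps onto $\mathrm{gr}\,\Lambda$.

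Give the elements of $K_n\setminus K_{n+1}$ the value $n-\frac23$. This is a 2-valuation on $K_2$ whose graded Lie algebra is abelian. After multiplying degrees by $\frac32$, Lazard's theorem [14, III.2.3.3] gives $\mathrm{gr}\,\mathbb Z_2[[K_2]]=S[\varepsilon]$. Our filtration is a good filtration of $\Lambda$ as a $\mathbb Z_2[[K_2]]$-module, and this module has rank $2^8$. So $\mathrm{gr}\,\Lambda$ has rank $2^8$ over $S[\varepsilon]$, and the surjection is injective. ∎

We use the following standard facts about a finitely generated $\Lambda$-module $A$; see [15], [25].

- Two good filtrations on $A$ lie within a bounded shift of each other. They induce good filtrations on submodules and quotients.
- The support of $\mathrm{gr}\,A$ in $\mathrm{Spec}\,S[\varepsilon]$ does not depend on the filtration. It contains the support of every $\mathbb Z_2[[K_2]]$-subquotient. Its dimension is written $\dim A$, so $\dim\Lambda=9$. The module $A$ is torsion over $\mathbb Z_2[[K_2]]$ exactly when $\dim A\le8$.
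- $\mathrm{Ext}^a(A,\Lambda)$ may be computed over $\mathbb Z_2[[K_2]]$, which has finite global dimension. It vanishes for $a<9-\dim A$, and its dimension is at most $\dim A$.

We pass between left and right modules by inversion in the group.

## 2. The rings $R$ and $D$

**Definition 2.1.** $c_3=x(\xi)$ and $c_5=x(\xi^2)$. The characteristic polynomial of $\xi$ is $X^3+c_4X+c_6$. Set
$$P=\mathrm{tr}(\xi^3+\xi\eta),\qquad Q=\mathrm{tr}(\xi^5+\xi\eta^2),\qquad q=\mathrm{tr}(\xi^2\eta),$$
$$R=S[c_3,c_5]/(c_3^2-P,\ c_5^2-Q),\qquad F=c_3c_5+q,\qquad D=R/(F).$$

Each $c_i$ has degree $i$ and is fixed by $G$. Since $[x(y),x(y')]=\mathrm{tr}(\xi[y,y'])$, the ring $R$ maps to the centre of $B$. It is a complete intersection, free of rank 4 over $S$. The square of each of its elements lies in $S$.

**Lemma 2.2.** $F,c_3,c_4,c_5,c_6$ is a regular sequence in $R$.

*Proof.* It suffices to show that the nilpotent $\xi$ over $k$ with
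$$\mathrm{tr}(\xi\eta)=\mathrm{tr}(\xi\eta^2)=\mathrm{tr}(\xi^2\eta)=0$$
form a set of dimension at most 3.

The $\xi$ with $\xi^2=0$ form an irreducible variety of dimension 4. On it $\mathrm{tr}(\xi\eta)$ is not identically 0: for $\xi=(1,\alpha,0)\otimes(\alpha,1,0)$ it is $(\alpha^2+\alpha)^2$.

If $\xi^2\ne0$, conjugate $\xi$ and $\eta$ together so that $\xi=E_{12}+E_{23}$. The equations give $\eta_{31}=0$ and $\eta_{21}=\eta_{32}=b$, say.

If $b=0$, then $\xi$ and $\eta$ preserve the same flag. This flag is then rational, and such $\xi$ lie in 21 spaces of dimension 3.

Suppose $b\ne0$. Use the trace form to identify differentials with matrices. As $d\eta=0$, the differentials of $c_6$, $c_4$, $q$, $\mathrm{tr}(\xi\eta)$, $\mathrm{tr}(\xi\eta^2)$ are
$$\xi^2,\quad \xi,\quad \xi\eta+\eta\xi,\quad \eta,\quad \eta^2.$$
Their lowest non-zero diagonals are those with $j-i=2,1,0,-1,-2$. So they are independent, and the local dimension is 3. ∎

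**Lemma 2.3.** The singular locus of $R$ has dimension at most 5.

*Proof.* It consists of the $\xi$ at which $dP=\xi^2+\eta$ and $dQ=\xi^4+\eta^2$ are dependent.

Suppose $\det\xi\ne0$, so that the eigenvalues of $\xi$ are distinct. Dependence gives $h(\xi^2)=h(\eta)$ for some $h=X^2+tX$. Now $\xi^2$ and $\eta$ have the same three eigenvalues, with spectral projectors $\Pi_i$ and $\Pi_i^{\rm Fr}$. On these eigenvalues $h$ takes some value only once. For that eigenvalue $\Pi_i=\Pi_i^{\rm Fr}$. So $\xi$ commutes with a rational idempotent of rank 1. Such $\xi$ form a set of dimension 4.

Suppose $\det\xi=0$ and $\xi$ is not nilpotent. Write $\xi=\alpha(1+\Pi)+\nu$, where $\alpha\neq0$, $\Pi$ is an idempotent of rank 1, and $\nu^2=\nu\Pi=\Pi\nu=0$. Then
$$dP=\alpha^2(\Pi+\Pi^{\rm Fr})+\nu^{\rm Fr},\qquad dQ=\alpha^4(\Pi+\Pi^{\rm Fr}).$$
The $\xi$ with $\nu=0$ form a set of dimension 5. If $\nu\ne0$, dependence makes $\Pi+\Pi^{\rm Fr}$ a multiple of $\nu^{\rm Fr}$. Then $\Pi\Pi^{\rm Fr}=\Pi^{\rm Fr}\Pi=\Pi^{\rm Fr}$, and $\Pi$ is again rational.

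Finally, the nilpotent cone is irreducible of dimension 6, and $E_{12}+E_{23}$ is not in the singular locus. ∎

**Theorem 2.4.** $R$ and $D$ are normal domains. Each homogeneous prime of height 1 in $R$ is principal.

*Proof.* We have $dF=c_5\,dc_3+c_3\,dc_5+dq$. So at a singular point of $D$, either $R$ is singular or $c_3=c_5=0$. By the last two lemmas these points form a set of dimension at most 5. Serre's criterion shows that $R$ and $D$ are normal. Being connected graded rings, they are domains.

For the last assertion we use logarithmic derivatives, following Samuel [21]. Let $\mathfrak p$ be the prime, and write $\mathfrak p\cap S=(h)$. The divisor of $h$ on $R$ is $\mathfrak p$ or $2\mathfrak p$. In the second case $dh/h$ is regular on the smooth locus.

The module $\Omega_R$ has projective dimension at most 1. By Lemma 2.3 it has depth at least 2 at each singular point. So $dh/h$ lies in $\Omega_R$. It has degree 0, while $\Omega_R$ is generated in positive degrees. Hence $dh=0$, and $h$ is a square in $R$. Its square root generates $\mathfrak p$. ∎

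**Lemma 2.5.** If $\mathfrak p\subset R$ has height 1, then $B_{\mathfrak p}$ is an Azumaya algebra of degree 8 over $R_{\mathfrak p}$.

*Proof.* The $\xi$ whose minimal polynomial has degree at most 2 form a set of dimension 5. So at $\mathfrak p\cap S$ the radical of the form $\mathrm{tr}(\xi[y,y'])$ has basis $\xi,\xi^2$, and the form is unimodular on a complement of rank 6. The Clifford algebra of the radical is $R_{\mathfrak p}$. That of the complement is Azumaya of degree 8. Their tensor product is $B_{\mathfrak p}$. ∎

For $v\ne0$ in $\mathbb F_2^3$, let $L_v\subset k\otimes\mathfrak g$ consist of the matrices having $v$ as an eigenvector.

**Lemma 2.6.** $F$ is the only non-zero homogeneous element of $R$ of degree at most 8 whose square vanishes on all seven $L_v$.

*Proof.* Let $\xi\in L_v$ have eigenvalue $u$ on $v$, and act as $A$ on the quotient by $v$. Then $A^2=uA+\det A$. Put $\delta=\xi^2+\eta$. It has trace 0 and kills $v$. We have
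$$P=\mathrm{tr}(\xi\delta),\qquad q=\mathrm{tr}(\xi^2\delta),\qquad Q=\mathrm{tr}\big(\xi(\xi^4+\eta^2)\big).$$
The matrix $\xi^4+\eta^2$ kills $v$ and acts as $u^2\delta$ on the quotient. So on $L_v$,
$$q=uP,\qquad Q=u^2P.$$
Hence $F^2=PQ+q^2$ vanishes on $L_v$. But $P$ does not: if $A$ is antidiagonal with entries $b,c$, then $P=bc(b+c)$.

Next, a form $f$ of degree at most 4 in $\xi$ that vanishes on all the $L_v$ is 0. To see this take a basis $v_1,v_2,v_3$ of $\mathbb F_2^3$, with sum $v_4$. The four vectors $y_i=\xi v_i\bmod v_i$ are coordinates on $k\otimes\mathfrak g$, since only scalars have all four $v_i$ as eigenvectors. Each monomial of $f$ involves each $y_i$. So $f$ is multilinear in $y_1,\dots,y_4$.

The space $L_{v_1+v_2}$ is defined by equations $l_1(y_1)=l_2(y_2)$ and $l_3(y_3)=l_4(y_4)$, with non-zero linear forms $l_i$. Rescaling $y_1$ and $y_3$ moves a general point into this space. So $f=0$.

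An element of $R$ of even degree at most 8 lies in $S$ or in $F+S$. This case is therefore settled.

An element of odd degree at most 7 is $\alpha c_3+\beta c_5$, where $\alpha$ is at most quadratic in $\xi$ and $\beta$ is at most linear. Its square is $P(\alpha+u\beta)^2$ on $L_v$, so $\alpha=u\beta$ there. On $L_v\cap L_{v'}$ the two eigenvalues are different functions, so $\beta$ vanishes on it. These intersections span $k\otimes\mathfrak g$. Hence $\beta=0$, and then $\alpha=0$. ∎

**Lemma 2.7.** The elements $1,c_3,c_4,c_5,c_3^2,c_6$ are a basis of the $G$-invariants of $D$ of degree at most 6.

*Proof.* In these degrees $D=S\oplus Sc_3\oplus Sc_5$. There is no invariant linear form on $\mathfrak g$. Polarization and Schur's lemma then show that $c_4$ is the only non-zero invariant quadratic form.

By Euler's formula $\mathrm{Sym}^3\mathfrak g$ is a summand of $\mathfrak g\otimes\mathrm{Sym}^2\mathfrak g$, so it is projective. Its dimension is 120. Its Brauer character at elements of orders 3 and 7 is the coefficient of $t^3$ in
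$$\frac{1-t}{(1-t^3)^3}\qquad\text{and}\qquad\frac1{(1-t)(1-t^7)}.$$
These coefficients are 3 and 1. So its invariants have dimension $(120+56\cdot3+48)/168=2$. They are spanned by $P$ and $c_6$, which are independent because only $P$ vanishes on the diagonal matrices. ∎

## 3. The Voronoi complex. $M$ is torsion

Voronoi's decomposition of $SL_3(\mathbb R)/SO(3)$ has five $\Gamma$-orbits of cells; see [24]. Each cell is an open simplex whose vertices are vectors of $\mathbb Z^3$, taken up to sign. In the table, $v_1,v_2,v_3$ is a basis of $\mathbb Z^3$.

| Dimension | Vertices besides $v_1,v_2,v_3$ | Order of stabilizer in $\Gamma$ | Order of stabilizer in $\Gamma_1$ | Number of $\Gamma_1$-orbits |
|---|---|---|---|---|
| 2 | none | 24 | 4 | 28 |
| 3 | $v_1+v_2$ | 12 | 2 | 28 |
| 3 | $v_1+v_2+v_3$ | 24 | 1 | 7 |
| 4 | $v_1+v_2,\ v_2+v_3$ | 8 | 1 | 21 |
| 5 | $v_1+v_2,\ v_2+v_3,\ v_1+v_2+v_3$ | 24 | 1 | 7 |

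The vertices of a cell are distinct mod 2. So an element of $\Gamma_1$ that stabilizes it can only change their signs. This gives the last two columns.

Let $C_5\to C_4\to C_3\xrightarrow{\partial}C_2$ be the complex of oriented cells, tensored over $\Gamma_1$ with $\Lambda$. Its $K_n$-coinvariants compute the Borel–Moore homology of $Y_n$. Therefore
$$H_i(C)=\varprojlim H^{5-i}(\Gamma_n,\mathbb Z_2)=H^{5-i}(\Gamma_1,\Lambda),$$
and $M=\mathrm{coker}\,\partial$. Filter $C_i$ by $\mathrm{Fil}^n\Lambda\cdot C_i$. Write $H(t)$ for the Hilbert series of $B[\varepsilon]$.

**Lemma 3.1.** Suppose a cell has a stabilizer of order $2^r$ in $\Gamma_1$. Its summand of $\mathrm{gr}\,C$ is $B[\varepsilon]/\sum B[\varepsilon]x(a)$, where $1+2a$ runs over the stabilizer. The Hilbert series of this summand is $H(t)/(1+t)^r$.

*Proof.* These $x(a)$ commute and have square 0. They generate an exterior algebra of dimension $2^r$, over which $B$ is free. Lifting a homogeneous basis gives a filtered basis of $\Lambda$ over the group ring of the stabilizer. The orientation character sends each $\gamma-1$ to $0$ or $-2$, and 2 has degree greater than 1. The result follows. ∎

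Consider pairs $(v,w)$ consisting of a vector of $\mathbb F_2^3$ and a linear form with $w(v)=1$. Call $(v,w)$ and $(v',w')$ *adjacent* if $v\ne v'$, $w\ne w'$ and $w(v')=w'(v)=1$. This relation is symmetric, and each pair has three neighbours. We identify $(v,w)$ with $v\otimes w$, an element of $\mathfrak g$ (matrices modulo scalars).

**Lemma 3.2.** Let $N$ be the quotient of $B\otimes\mathfrak g$ by the submodule generated by the $x(a)\otimes a'$ with $a,a'$ adjacent. Then $\mathrm{coker}(\mathrm{gr}\,\partial)$ is a quotient of $N[\varepsilon]$.

*Proof.* Reduce the vertices mod 2. The orbits of 2-cells become the 28 bases of $\mathbb F_2^3$. The orbits of 3-cells become the 35 sets of four points in the Fano plane. So in degree 0 the cokernel is $H_2$ of the simplex on seven points relative to the seven lines. This is $H_1$ of the incidence graph, which is the Steinberg module $\mathfrak g$.

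Take a basis $v_i$ with dual basis $w_i$. Its class is non-zero and fixed by the permutations of the basis. So it is $(\sum v_i)\otimes(\sum w_i)$. By Lemma 3.1 this class is killed by the $x(v_i\otimes w_i)$. The $(v_i,w_i)$ are exactly its three neighbours. ∎

**Lemma 3.3.** $N$ is a torsion $S$-module.

*Proof.* It is enough to find one point $\xi$ at which the fibre of $N$ is 0.

Identify $\mathbb F_2^3$ and its dual with $\mathbb F_8$, using the trace. Over $k$ take the coordinates $v^{2^i}$, $i\in\mathbb Z/3$. Then $v\otimes w$ has matrix $(v^{2^i}w^{2^j})$, and $E_{ij}^{\rm Fr}=E_{i+1,j+1}$.

Choose non-zero $m_0,m_1,m_2$ in $k$ with $\sum m_i=0$ and $\sum1/m_i\ne0$. Let $\xi$ be the diagonal matrix of trace 0 with $\xi_i+\xi_{i+1}=m_i^2$. The quadratic form of Definition 1.1 becomes
$$\sum m_i^2\,(y_{ii}^2+y_{i+1,i}\,y_{i,i+1}).$$
So the fibre of $B$ is an $8\times8$ matrix algebra over a commutative local ring. Its one simple module $V$ has a basis $u_0,\dots,u_7$ on which
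$$x(y)=\sum m_i\,(y_{ii}+y_{i+1,i}\,r_i+y_{i,i+1}\,l_i).$$
Here $r_i$ changes the $i$th binary digit of the subscript from 0 to 1, and kills $u_n$ if that digit is already 1. The operator $l_i$ does the reverse. Put $\sigma_i=r_i+l_i$.

We must show that a linear map $\varphi:k\otimes\mathfrak g\to V$ is 0 if $x(a)\varphi(a')=0$ for all adjacent $a,a'$.

The group $\mathbb F_8^\times\subset G$ acts on $E_{i+1,i}$ and $E_{i,i+1}$ with weights $2^i$ and $-2^i$ mod 7. Let it act on $u_n$ with weight $n$. It then acts on the space of such $\varphi$. So we may assume that $\varphi$ raises weights by a fixed $r\in\mathbb Z/7$.

Put $A_i=E_{ii}+E_{i+1,i}+E_{i,i+1}$ and $a=1\otimes1=A_0+A_1+A_2$. The neighbours of $a$ are the $\theta\otimes\theta$ with $\theta^3=\theta^2+1$. Modulo scalars, $\theta\otimes\theta=\sum(\theta^3)^{2^i}A_i$. These neighbours therefore have the same span as the $A_i+A_j$. Also
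$$x(A_i)=m_i(1+\sigma_i),\qquad x(a)=\sum m_i\sigma_i.$$
Write $f=\varphi(a)=\sum f_nu_n$. Our equations say:

(i) $m_i(1+\sigma_i)f$ does not depend on $i$.

(ii) $x(a)\varphi(A_i+A_j)=0$ for all $i,j$.

The vector in (i) is fixed by each $\sigma_i$, so it is $b\sum u_n$ for some $b$. Thus changing the $i$th digit of $n$ changes $f_n$ by $b/m_i$.

Modulo scalars, $a$ is the sum of the six off-diagonal $E_{ij}$. These have distinct non-zero weights. So their images under $\varphi$ are the weight components of $f$, and $f_n=0$ when $n\equiv r\bmod 7$.

Suppose $b=0$. Then $f=0$, and $\varphi$ kills the off-diagonal $E_{ij}$. Since $x(a)$ is injective on each weight space of $V$, (ii) shows that $\varphi$ kills the diagonal matrices too.

Suppose $b\ne0$. If $r=0$, then $0=f_0+f_7=b\sum1/m_i$, which is false. If $r\neq0$, we may assume $r=1$. Indeed (i) and (ii) keep their form when we rotate the indices, and when we transpose the matrices and replace $n$ by $7-n$. Now
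$$\varphi(A_1+A_2)=hu_1+f_3u_3+f_4u_4+f_5u_5+f_6u_6$$
for some $h$. The coefficient of $u_6$ in (ii) is $m_1f_4$. So
$$0=f_1+f_4=b(1/m_0+1/m_2)=bm_1/(m_0m_2),$$
which is again false. ∎

**Theorem 3.4.**

1. $M$ is torsion, and $H^j(\Gamma_1,\Lambda)=0$ for $j\ne3$.
2. $\mathrm{Ext}^a(M,\Lambda)=0$ for $a\ne1,3$, and $\mathrm{Ext}^3(M,\Lambda)=\mathbb Z_2$.
3. $M$ has a good filtration for which every associated prime of $\mathrm{gr}\,M$ in $S[\varepsilon]$ has height 1.

*Proof.* Lemmas 3.2 and 3.3 show that $M$ is torsion. Put
$$\tilde H_b=H_b(\Gamma_1,\Lambda)=\varprojlim H_b(\Gamma_n,\mathbb Z_2).$$
Then $\tilde H_0=\mathbb Z_2$, and the congruence subgroup property [1] gives $\tilde H_1=0$.

The group $\Gamma_2$ has cohomological dimension 3 by [4], and Euler characteristic 0 by the table. So $\tilde H_3$ is torsion-free, and its rank is that of $M$. Hence $\tilde H_3=0$, and then $\tilde H_2$ is torsion.

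The spectral sequence $\mathrm{Ext}^a(\tilde H_b,\Lambda)\Rightarrow H^{a+b}(\Gamma_1,\Lambda)$ now gives (1). It also gives $M=\mathrm{Ext}^1(\tilde H_2,\Lambda)$. Dualizing back gives $\mathrm{Ext}^a(M,\Lambda)=\tilde H_{3-a}$, which proves (2).

Write $\tilde H_2$ as a quotient of a finite sum $\bigoplus\Lambda/\Lambda h_i$, with $0\ne h_i\in\mathbb Z_2[[K_2]]$. The kernel is torsion, so $M$ embeds in $\bigoplus\Lambda/h_i\Lambda$. Give $M$ the induced filtration. Then $\mathrm{gr}\,M$ embeds in $\bigoplus B[\varepsilon]/(\bar h_i)$, where $\bar h_i\in S[\varepsilon]$ is the leading term of $h_i$. As $B$ is free over $S$, we get (3). ∎

**Corollary 3.5.** $\mathbb T$ is the inverse limit of the Hecke algebras $\mathbb T_{n,m}$ of the groups $H^3(\Gamma_n,\mathbb Z/2^m)$. The Hecke action on every $H^j(\Gamma_n,\mathbb Z/2^m)$, $n\ge2$, factors through $\mathbb T$.

*Proof.* Let $A$ be a finitely generated $\mathbb Z_2[[K_2]]$-module. By right exactness $H^3(\Gamma_2,A)=M\otimes A$. Taking $A=\mathbb Z/2^m[K_2/K_n]$ gives the first assertion. By Theorem 3.4(1) and dimension shifting, $H^j(\Gamma_2,A)$ embeds Hecke-equivariantly in $H^3(\Gamma_2,A')$ for a syzygy $A'$ of $A$. This gives the second. ∎

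## 4. The graded module attached to $M$

For a torsion module $A$ with a good filtration, set
$$e(A)=\lim_{n\to\infty}\frac{\mathrm{length}(A/\mathrm{Fil}^nA)}{\mathrm{length}(\mathrm{Fil}^{n-1}\Lambda/\mathrm{Fil}^n\Lambda)}.$$
The denominator is asymptotic to a constant times $n^8$, and $e(A)$ does not depend on the filtration. Equivalently, $e(A)$ is the limit as $t\to1$ of the Hilbert series of $\mathrm{gr}\,A$ divided by $(1-t)H(t)$.

**Lemma 4.1.** $e(M)\le1$.

*Proof.* Let $h_i$ be the length of $H_i(C/\mathrm{Fil}^nC)$. We must bound $h_2$. By Lemma 3.1 the alternating sum of the Hilbert series of the $\mathrm{gr}\,C_i$ is
$$H(t)\Big(\frac{28}{(1+t)^2}-\frac{28}{1+t}-7+21-7\Big)=7H(t)\frac{(1-t)^2}{(1+t)^2}.$$
So $h_2-h_3+h_4-h_5=O(n^7)$, and
$$h_2\le h_3+h_5+O(n^7).$$

Since $H_3(C)=0$, the number $h_3$ is the length of $(\partial C_3\cap\mathrm{Fil}^nC_2)/\partial\,\mathrm{Fil}^nC_3$. There is a constant $c$ with $\partial C_3\cap\mathrm{Fil}^{n+c}C_2\subset\partial\,\mathrm{Fil}^nC_3$ for all $n$. So this quotient embeds in
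$$\mathrm{Fil}^nC_2/(\partial\,\mathrm{Fil}^nC_3+\mathrm{Fil}^{n+c}C_2).$$
The length of the latter is at most the dimension of the part of $N[\varepsilon]$ with degrees in $[n,n+c)$. By Lemma 3.3 this is $O(n^7)$.

Each 4-cell lies on two 5-cells, and the symmetric space is connected. So $H_5(C/\mathrm{Fil}^nC)$ consists of the elements of $\Lambda/\mathrm{Fil}^n\Lambda$ fixed by $\Gamma_1$. Now $x(E_{12})$ is not a zero-divisor, since its square is $z(E_{12})$. So a fixed element lies in $\mathrm{Fil}^{n-1}\Lambda/\mathrm{Fil}^n\Lambda$. This bounds $h_5$ and proves the lemma. ∎

For the lower bound we use Borel–Serre duality [4]. Let $\mathrm{St}$ be the group of 1-cycles on the incidence graph of lines and planes in $\mathbb Q^3$. Each basis of $\mathbb Q^3$ gives a hexagon in this graph. Duality gives an identification
$$M=\mathbb Z_2[[K]]\otimes_\Gamma\mathrm{St},$$
compatible with the Hecke operators.

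**Lemma 4.2.** The support of $M$ contains $L_v\times\{\varepsilon=0\}$ for each $v$.

*Proof.* As $K$ acts on $M$, it is enough to take $v$ to be the first standard basis vector. Let $\mathcal P\subset K$ be the stabilizer of its line, and $U$ the unipotent radical. So $\mathcal P/U=GL_2(\mathbb Z_2)$.

Let $\mathrm{St}_2$ be the group of divisors of degree 0 on $\mathbb P^1(\mathbb Q)$, and put
$$M_2=\mathbb F_2[[GL_2(\mathbb Z_2)]]\otimes_{GL_2(\mathbb Z)}\mathrm{St}_2.$$
The Farey tessellation presents $\mathrm{St}_2$ by edges and triangles, whose stabilizers have orders 8 and 12. The level 4 subgroup has index 96. So over its Iwasawa algebra, $M_2$ has 12 generators and 8 relations. It therefore contains a free module of rank 1.

Restricting a cycle to the edges at each line maps $\mathrm{St}$ to the module induced from $\mathrm{St}_2$. We get a map
$$M\to\mathbb F_2[[K]]\otimes_{\mathbb F_2[[\mathcal P]]}M_2.$$
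As a $\Lambda$-module the target has seven summands, one for each line mod 2. Project to the summand belonging to $v$, which is generated by $1\otimes M_2$.

Take $g\in\mathcal P$ and a basis $v,v_2,v_3$ of $\mathbb Z^3$. The tensor of $g$ with the hexagon of this basis projects to the $g$-translate of the Farey edge from $v_2$ to $v_3$. So $M$ maps onto the summand.

That summand contains $\mathbb F_2[[K_2/(U\cap K_2)]]$. The graded module of the latter is $S/(z(E_{12}),z(E_{13}))$, whose support is $L_v$. ∎

From now on $M$ carries the filtration of Theorem 3.4(3).

**Theorem 4.3.** $\mathrm{gr}\,M$ is killed by $F$ and is torsion-free over $D[\varepsilon]$. Its generic fibre is a simple module. Its ring of $B[\varepsilon]$-endomorphisms is $D[\varepsilon]$.

*Proof.* The support of $M$ lies in that of $N[\varepsilon]$. So by Lemma 3.3 and Theorem 2.4, the associated primes of $\mathrm{gr}\,M$ in $R[\varepsilon]$ are generated by homogeneous elements $F_i$ of $R$. By Lemma 2.5 the length of $\mathrm{gr}\,M$ at $(F_i)$ is $8a_i$ for an integer $a_i$. Put $F'=\prod F_i^{a_i}$.

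The ranks of $R$ and $B$ over $S$ are 4 and 256. Therefore
$$e(M)=8\cdot\tfrac4{256}\cdot\deg F'=\tfrac18\deg F'.$$
Lemma 4.1 gives $\deg F'\le8$. Lemma 4.2 shows that $F'^2$ vanishes on each $L_v$. By Lemma 2.6, $F'=F$.

So $(F)$ is the only associated prime, and the length there is 8. By Lemma 2.5 the localization of $\mathrm{gr}\,M$ at $(F)$ is simple, and its endomorphisms are the scalars from the fraction field of $D[\varepsilon]$. The module $\mathrm{gr}\,M$ embeds in this localization. A scalar preserving $\mathrm{gr}\,M$ is integral over $D[\varepsilon]$, and $D[\varepsilon]$ is normal. ∎

**Corollary 4.4.** $M$ has dimension 8 and no 2-torsion. For $j=2,3$, the dimension of $H^j(\Gamma_n,\mathbb F_2)$ lies between two positive multiples of $2^{7n}$.

*Proof.* The first assertion follows from the theorem. It shows that $M/2M$ has dimension 7.

Let $I$ be the maximal ideal of $\mathbb F_2[[K_2]]$. The kernel of the map to $\mathbb F_2[K_2/K_n]$ lies between $I^{8\cdot2^{n-2}}$ and $I^{2^{n-2}}$. Since $H^3(\Gamma_n,\mathbb F_2)$ is the module of $K_n$-coinvariants of $M/2M$, we get the case $j=3$.

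The groups $H^0$ and $H^1$ have dimensions 1 and 8, and the Euler characteristic is 0. This gives the case $j=2$. ∎

## 5. The leading terms of Hecke operators

Let $\mathbb T^\nu$ consist of the $u\in\mathbb T$ with $u\,\mathrm{Fil}^nM\subset\mathrm{Fil}^{n+\nu}M$ for all $n$. This is an exhaustive and separated filtration by closed subgroups.

**Lemma 5.1.** $\mathrm{gr}\,\mathbb T$ is a subring of $D[\varepsilon]^G$. So $\mathbb T$ is a local domain with residue field $\mathbb F_2$, and its maximal ideal is $\mathfrak m=\mathbb T^{3/2}$.

*Proof.* A non-zero element of $\mathrm{gr}\,\mathbb T$ induces a non-zero endomorphism of $\mathrm{gr}\,M$. By Theorem 4.3, only the $G$-invariance needs proof.

An element $g\in K$ acts semilinearly on $M$. There is a largest $\nu(g)$ by which it raises the filtration. It induces a non-zero semilinear endomorphism of $\mathrm{gr}\,M$, which is injective by Theorem 4.3. So $g\mapsto\nu(g)$ is a homomorphism. It vanishes on $K_1$, and hence on $K$.

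Thus $G$ acts on $\mathrm{gr}\,M$, compatibly with its action on $D[\varepsilon]$. This action commutes with $\mathrm{gr}\,\mathbb T$. ∎

Let $\mathcal T$ be the diagonal torus of $K=PGL_3(\mathbb Z_2)$, and put $O=\mathbb Z_2[[\mathcal T/(\mathcal T\cap\Gamma)]]$. For $y\in\mathbb Z_2^\times$, let $d_i(y)\in O$ be the class of the diagonal matrix with $y^{-1}$ in place $i$ and 1 elsewhere. Define characters
$$\chi_1(y)=y^{-1}d_1(y),\qquad\chi_2(y)=d_2(y),\qquad\chi_3(y)=y\,d_3(y).$$
Their product is 1. Call their sum $\tau$.

Filter $O$ by giving 2 degree $\frac32$ and the $d_i(5)-1$ degree 2. Then $\mathrm{gr}\,O=\mathbb F_2[\varepsilon,s_1,s_2]$, where $s_i$ is the leading term of $\chi_i(5)-1$ and $s_1+s_2+s_3=0$.

**Lemma 5.2.** There is a continuous homomorphism $\beta:\mathbb T\to O$ with
$$\beta(T_{p,1})=p\,\tau(p),\qquad\beta(T_{p,2})=p\,\tau(p^{-1}),\qquad\beta(\mathbb T^\nu)\subset\mathrm{Fil}^\nu O.$$

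*Proof.* Let $\mathcal U\subset K$ be the upper unitriangular group. A cycle in $\mathrm{St}$ is a combination of flags, and $\Gamma$ is transitive on flags. So $M$ maps to
$$I=\mathbb Z_2[[K/(\mathcal T\cap\Gamma)\,\mathcal U]],$$
on which $O$ acts from the right.

A Hecke operator takes $g\otimes f$ to $\sum g\delta^{-1}\otimes\delta f$, summed over coset representatives $\delta$. Take the $\delta$ in Hermite normal form, so that they fix the standard flag. Writing $d_i$ for $d_i(p)$, we find that $T_{p,1}$ and $T_{p,2}$ act on $I$ by
$$d_1+pd_2+p^2d_3\qquad\text{and}\qquad d_1d_2+pd_1d_3+p^2d_2d_3.$$
These are the stated values. (The opposite convention for Hecke operators interchanges $T_{p,1}$ and $T_{p,2}$. This affects none of our results.)

Each element of the open and closed set $K_1\mathcal U$ is uniquely $u^-tu$, with $u^-\in K_1$ lower unitriangular, $t\in\mathcal T$ and $u\in\mathcal U$. Send it to $t$, and send the rest of $K$ to 0. This gives an $O$-linear map $I\to O$, and so a map $\pi:M\to O$.

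The standard hexagon gives an $m_0\in M$ with $\pi(m_0)=1$. Set $\beta(u)=\pi(um_0)$. Then $\pi(um)=\beta(u)\pi(m)$ for all $u\in\mathbb T$, by continuity. So $\beta$ is a homomorphism.

Consider the following generators of $K_1$, in order: the three lower $1+2E_{ij}$, the matrices defining $d_1(5)$ and $d_2(5)$, two sign matrices, and the three upper $1+2E_{ij}$. Form the ordered monomials in the $\gamma-1$, using each sign matrix at most once. Their leading terms are a basis of $B$.

The map $\Lambda\to I\to O$ sends each such monomial to 0 or to a monomial of the same degree. So $\pi(\mathrm{Fil}^n\Lambda\cdot M)\subset\mathrm{Fil}^nO$. If $u\in\mathbb T^\nu$, it follows that $\beta(u)^j=\pi(u^jm_0)$ lies in $\mathrm{Fil}^{j\nu-c}O$, with $c$ independent of $j$. As $\mathrm{gr}\,O$ is a domain, $\beta(u)\in\mathrm{Fil}^\nu O$. ∎

**Theorem 5.3.** $\mathrm{gr}\,\mathbb T$ contains $\varepsilon,c_3,c_4,c_5,c_6$.

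*Proof.* By Dirichlet's theorem the closed ring $\beta(\mathbb T)$ contains every $\tau(y)$. So it contains $\tau(y)+\tau(-y)=2\chi_2(y)$. It therefore contains
$$\mu_1=2(\chi_2(5)-1),\qquad\mu_2=2(\chi_2(5)-1)^2.$$
It also contains the second and third elementary symmetric functions $b_2,b_3$ of the $\chi_i(5)-1$.

Put $s=s_1^2+s_1s_2+s_2^2$. The nine elements
$$1,\ 2,\ 4,\ 8,\ \mu_1,\ 2\mu_1,\ b_2,\ 2b_2,\ \mu_2$$
have the leading terms
$$1,\ \varepsilon,\ \varepsilon^2,\ \varepsilon^3,\ \varepsilon s_2,\ \varepsilon^2s_2,\ s,\ \varepsilon s,\ \varepsilon s_2^2.$$
These are independent and have degree less than 6. So the image of $\mathbb T/\mathbb T^6$ in $O/\mathrm{Fil}^6O$ has length at least 9.

By Lemma 2.7, the part of $D[\varepsilon]^G$ of degree less than 6 has the basis
$$1,\ \varepsilon,\ \varepsilon^2,\ \varepsilon^3,\ c_3,\ \varepsilon c_3,\ c_4,\ \varepsilon c_4,\ c_5.$$
There are only nine elements here. So all of them lie in $\mathrm{gr}\,\mathbb T$, and $\mathbb T/\mathbb T^6\to O/\mathrm{Fil}^6O$ is injective.

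Choose $w\in\mathbb T$ with $\beta(w)=b_3$. The leading term of $b_3$ is $s_1s_2s_3$, of degree 6. So $w\in\mathbb T^6$.

Choose $u\in\mathbb T$ with leading term $c_3$. In degree 3, $\mathrm{gr}\,O$ is spanned by $\varepsilon^2$. After subtracting 4 from $u$ if necessary, we may assume $\beta(u)\in\mathrm{Fil}^{7/2}O$.

The classes of $16$, $4u$, $u^2$ in $\mathrm{gr}^6\mathbb T$ are independent. Their images in $\mathrm{gr}^6O$ are $\varepsilon^4$, 0, 0, while $w$ maps to $s_1s_2s_3$. So $\mathrm{gr}^6\mathbb T$ has dimension at least 4. But in degree 6, $D[\varepsilon]^G$ has the basis $\varepsilon^4,\varepsilon^2c_3,c_3^2,c_6$. Hence $c_6\in\mathrm{gr}\,\mathbb T$. ∎

## 6. The algebra $\mathbb T$ acting on $M$

Let $\mathcal G$ be the Galois group of the largest extension of $\mathbb Q$ unramified at all odd primes. We use the following case of Scholze's theorem [22, Theorem 5.4.1], twisted by a power of the cyclotomic character.

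*There is an integer $N_0$ with the following property. Each $\mathbb T_{n,m}$ has an ideal $J$ with $J^{N_0}=0$, and there is a continuous 3-dimensional determinant of $\mathcal G$ over $\mathbb T_{n,m}/J$ for which $\mathrm{Frob}_p$ has characteristic polynomial*
$$X^3-p^{-1}T_{p,1}X^2+p^{-1}T_{p,2}X-1\qquad(p\text{ odd}).\tag{$*$}$$

Determinants are meant in Chenevier's sense [7]. Our $Y_n$ is Scholze's space for $GL_3$, with level $K_n\cdot(1+4\mathbb Z_2)$ at 2. The central Hecke operators act trivially on its cohomology.

**Lemma 6.1.** There is a continuous determinant over $\mathbb T$ satisfying $(*)$. It factors through the maximal pro-2 quotient $\mathcal G_2$ of $\mathcal G$. Its trace $t$ takes the value $-1$ at a complex conjugation $c$.

*Proof.* For each $n,m$, the pairs consisting of an ideal $J$ and a determinant as above form a non-empty set. It is finite, by Chebotarev's theorem. These sets form an inverse system, so there is a compatible choice. The limit of the ideals is nilpotent. It is therefore 0, since $\mathbb T$ is a domain. This gives the determinant.

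By Lemma 5.2, $\beta\circ t$ is $\tau$ composed with the cyclotomic character. So the determinant is trivial modulo $\mathfrak m$. By [7, Lemma 3.8] it factors through $\mathcal G_2$.

By [7, Theorem 2.12] it comes from a representation $\rho_{\mathbb T}$ in $SL_3$ over an algebraic closure of the fraction field of $\mathbb T$. So $t(c)$ is 3 or $-1$. Finally, $\beta(t(c))=\tau(-1)=-1$. ∎

The Frattini quotient of $\mathcal G_2$ is $\mathrm{Gal}(\mathbb Q(\zeta_8)/\mathbb Q)$. So $c$ and $g=\mathrm{Frob}_5$ generate $\mathcal G_2$ topologically. The two-generator property of this group is used in the same way for $GL_2$ in [2] and [7].

**Lemma 6.2.** Consider representations $\rho$ of $\mathcal G_2$ in $SL_3$ of a field, for which $\omega=1+\rho(c)$ has rank at most 1 and trace 2. The trace of any word in $c$ and $g^{\pm1}$ is a polynomial over $\mathbb Z$ in the traces of $g$, $g^{-1}$, $cg$, $cg^{-1}$. The polynomial does not depend on $\rho$.

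*Proof.* Omit $\rho$ from the notation and put $w_j=\mathrm{tr}(\omega g^j)$. Substitute $\omega-1$ for $c$ in the word and expand. Because $\omega$ has rank at most 1,
$$\mathrm{tr}(\omega g^{j_1}\cdots\omega g^{j_r})=w_{j_1}\cdots w_{j_r}.$$
The sequences $w_j$ and $\mathrm{tr}\,g^j$ satisfy the recursion given by the characteristic polynomial of $g$. Its middle coefficients are $-\mathrm{tr}\,g$ and $\mathrm{tr}\,g^{-1}$. Lastly, $w_0=2$ and $w_{\pm1}=\mathrm{tr}\,g^{\pm1}+\mathrm{tr}\,cg^{\pm1}$. ∎

**Theorem 6.3.** $\mathbb T=\mathbb Z_2[[X_1,X_2,X_3,X_4]]$.

*Proof.* Lemma 6.2 applies to $\rho_{\mathbb T}$. So the four elements $t(g^{\pm1})-1$ and $t(cg^{\pm1})-1$ make $\mathbb T$ a quotient of a power series ring over $\mathbb Z_2$ in four variables.

If the quotient were proper, the length of $\mathbb T/\mathfrak m^n$ would be $O(n^4)$. But $\mathfrak m^n\subset\mathbb T^{3n/2}$. By Theorem 5.3 and Lemma 2.2, $\mathrm{gr}\,\mathbb T$ contains a polynomial ring in five variables. So the length is at least a positive multiple of $n^5$. Hence $\mathbb T$ is the power series ring.

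It remains to replace the $t(cg^{\pm1})$ by the operators at 3. Let $\mathfrak a=(2,\mathfrak m^2)$. Suppose a word $\gamma$ contains $c$ exactly $r$ times, and its exponents of $g$ sum to $j$. Each $w_i$ lies in $\mathfrak m$. So the expansion in Lemma 6.2 gives
$$t(\gamma)\equiv t(g^j)+r\,w_j\pmod{\mathfrak a}.$$

Put $u=\rho_{\mathbb T}(g)-1$. Its characteristic polynomial is $X^3$ modulo $\mathfrak m$, so $u^4\in\mathfrak m\,u\,\mathbb T[u]$. The traces of elements of $u\,\mathbb T[u]$ and of $\omega\,\mathbb T[u]$ lie in $\mathfrak m$. Also $g^4-1\equiv u^4\bmod2$. It follows that $t(g^j)$ and $w_j$ modulo $\mathfrak a$ depend only on $j\bmod4$.

So $t(\gamma)\bmod\mathfrak a$ depends only on the image $(-1)^r5^j$ of $\gamma$ in $(\mathbb Z/16)^\times$. By continuity this holds on all of $\mathcal G_2$. Since $3\equiv-5^{-1}\bmod16$, we get
$$t(\mathrm{Frob}_3^{\pm1})\equiv t(cg^{\mp1})\pmod{\mathfrak a}.$$
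By $(*)$ the $X_i$ are therefore a basis of $\mathfrak m/\mathfrak a$. ∎

The next theorem is a form of "miracle flatness"; compare [11]. Our $M$ is not Cohen–Macaulay, so we give a direct argument.

**Theorem 6.4.** $M$ is a product of copies of $\mathbb T$, and $\dim M/\mathfrak mM=3$.

*Proof.* Suppose a subquotient of some $M^r$ is killed by $\mathfrak m$. By Theorem 5.3 its graded module is a module over $D/(c_3,c_4,c_5,c_6)$. By Lemma 2.2 it has dimension at most 3. This applies to the homology of the Koszul complex $\mathcal K$ of $2,X_1,\dots,X_4$ on $M$.

Put $\mathcal K^*=R\mathrm{Hom}(\mathcal K,\Lambda)$. It follows that $H^b(\mathcal K^*)$ vanishes for $b<6$, and has dimension at most 3 for all $b$.

The cohomology of $\mathcal K^*$ is also the abutment of a spectral sequence starting from the Koszul cohomology of the $\mathrm{Ext}^a(M,\Lambda)$. By Theorem 3.4(2) only $a=1$ and $a=3$ occur. The first contributes in degrees at most 6. The second is $\mathbb Z_2$, and contributes finite groups in degrees at most 8. So $H^b(\mathcal K^*)$ is finite for $b=7,8$, and is 0 for $b>8$.

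Now dualize again. The group $\mathrm{Ext}^a(H^b(\mathcal K^*),\Lambda)$ contributes to $H_{b-a}(\mathcal K)$. It can be non-zero only if $b=6$ and $a\ge6$, or if $b\in\{7,8\}$ and $a\ge9$. Hence $H_i(\mathcal K)=0$ for $i>0$. In particular $\mathrm{Tor}_1^{\mathbb T}(M,\mathbb F_2)=0$.

Lift a topological basis of $M/\mathfrak mM$. This maps a product of copies of $\mathbb T$ onto $M$. The vanishing of Tor and Nakayama's lemma for compact modules show that the kernel is 0.

Finally, $M/\mathrm{Fil}^nM$ is killed by $\mathfrak m^{n+c}$ for some constant $c$. So its length is at most $O(n^5)$ times that of $M/(\mathfrak mM+\mathrm{Fil}^nM)$. As $\dim M=8$, we get $\dim M/\mathfrak mM\ge3$. ∎

**Corollary 6.5.** $W$ has a basis $m^\alpha_{i_1,i_2,i_3,i_4}$, where $\alpha$ runs over an index set and the $i_j$ are integers $\ge0$, with the following property. The operator $X_j$ lowers $i_j$ by 1 if $i_j>0$, and kills the basis element if $i_j=0$. The completed Hecke algebra of $W$ is $\mathbb F_2[[X_1,\dots,X_4]]$.

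*Proof.* Take the basis dual to the monomials in each factor of $M/2M$. ∎

**Corollary 6.6.** Let $\rho$ be as in (3) of section 1. There is a continuous homomorphism $\lambda:\mathbb T\to\mathcal O_E$ that takes $(*)$ to the characteristic polynomial of $\rho(\mathrm{Frob}_p)$, for each odd $p$. There is also a non-zero continuous additive map $f:M\to\mathcal O_E$ with $f(um)=\lambda(u)f(m)$ for all $u\in\mathbb T$ and $m\in M$.

*Proof.* The matrix $1+\rho(c)$ has rank at most 1 and trace 2. In characteristic 2 this holds because its square is 0. As the image of $\rho$ is pro-2, all traces of $\rho$ are congruent to 1 modulo the maximal ideal of $\mathcal O_E$.

By the proof of Theorem 6.3 there is a $\lambda$ for which $\lambda\circ t$ and $\mathrm{tr}\,\rho$ agree at $g^{\pm1}$ and $cg^{\pm1}$. By Lemma 6.2 and continuity they agree everywhere. To get $f$, project $M$ onto one factor $\mathbb T$ and apply $\lambda$. ∎

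When $E$ has characteristic 0, $\mathrm{Hom}_{\rm cts}(M,\mathcal O_E)$ is the completed compactly supported cohomology of the $Y_n$ in degree 2. So Theorems 6.3 and 6.4, with Corollaries 4.4, 6.5 and 6.6, give the four results of section 1.

The self-dual eigensystems satisfy $X_1=X_2$ and $X_3=X_4$. They therefore lie in a subset of codimension 2 in $\mathrm{Spec}\,\mathbb T$, while Corollary 6.6 applies to every representation in (3). We have treated only the prime 2 and tame level 1. The argument depends on the agreement of the bounds in Lemmas 4.1 and 2.6, and we make no claim about other primes or levels.
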